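\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ncl}{\mathtt{Ncl}}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A Rice theorem for finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
(1) The computable invariants of finitely presented marked groups are exactly
the effectively convergent integer combinations of the tests ``$Q$ is a marked
quotient'', where $Q$ has solvable word problem. (2) A computable isomorphism
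invariant of finitely presented groups depends only on the largest quotient
that is residually a group with solvable word problem and no copy of
Thompson's group $F$. In particular, no decidable property distinguishes $F$
from $\Z^2$, or $V$ from the trivial group. (3) On the finitely presented
groups generated by copies of $[F,F]$, isomorphism is computably isomorphic to
provable equivalence in Peano arithmetic.
\end{abstract}

\maketitle

\section{Introduction}
A \emph{computable invariant} of finitely presented (f.p.) groups is a
computable function $\Phi$ from finite presentations to $\Z$ such that
\[
\la X;R\ra\cong\la Y;S\ra \ \Rightarrow\ \Phi(\la X;R\ra)=\Phi(\la Y;S\ra).
\]
The invariants with values in $\{0,1\}$ are the \emph{decidable properties}.
Rice's theorem says that the analogous invariants of c.e.\ sets are constant.
Rauzy~\cite{Rauzy} proved the same for recursively presented groups.

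For finite presentations the theorem of Adian and Rabin~\cite{Adian,Rabin} is
often called the analogue of Rice's theorem, but it concerns only Markov
properties. Later results, such as that of Bridson and Wilton~\cite{BW} on the
existence of finite quotients, treat further properties individually. On the
other hand, nonconstant invariants abound. One can compute the abelianization,
count the homomorphisms to a given finite group, and decide, by
Makanin~\cite{Makanin}, whether there is a nonabelian free quotient.
Rauzy~\cite{Rauzy} discusses several respects in which the Adian--Rabin theorem
is an incomplete answer, among them a gap concerning the recognition of
\emph{marked} groups, that is, groups with a fixed tuple of generators.

The same issue arises in the theory of computably enumerable equivalence
relations (ceers). Miller~\cite{Miller71} showed that every ceer is computably
reducible to the isomorphism relation $\cong_{f.p.}$ between finite
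presentations. Nies and Sorbi~\cite{NS} conjectured that $\cong_{f.p.}$ is
computably isomorphic to provable equivalence in Peano arithmetic. This would
make any two isomorphism classes effectively inseparable, so each nonconstant
computable invariant is an obstruction. The abelianization is one; see
\cite[Part~5]{Blog}, where the question is raised again for perfect groups (for
which homomorphisms to $A_5$ are an obstruction). What remains is to find out
what the obstructions are, and where they vanish.

In Theorem~\ref{thm:marked} we determine all computable invariants of marked
f.p.\ groups. They are the effectively convergent integer combinations of the
tests ``$Q$ is a marked quotient'', where $Q$ has solvable word problem. Thus
two marked groups have the same decidable properties if and only if they have
the same quotients with solvable word problem. We deduce that on two or more
generators the free group is the only marked group that can be recognized
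(Corollary~\ref{cor:recognition}).

For abstract groups there is a second constraint, which comes from Thompson's
group $F$. Let $\CC$ be the class of finitely generated groups that have
solvable word problem and no subgroup isomorphic to $F$. Let $G_\CC$ be the
largest quotient of $G$ that is residually in $\CC$. Our main result,
Theorem~\ref{thm:main}, states that
\[
G_\CC\cong H_\CC\ \Rightarrow\ \Phi(G)=\Phi(H)
\]
for all f.p.\ groups $G,H$ and \emph{every} computable invariant $\Phi$. For
instance, every decidable property of $\Z^2$ holds for $F$, and every decidable
property of the trivial group holds for Thompson's simple groups $T$ and $V$.
In Theorem~\ref{thm:PA} we show that the conjecture of Nies and Sorbi is true
on the c.e.\ class of groups generated by copies of $[F,F]$.

For abstract groups we obtain a sufficient condition for having the same
invariants, not a characterization. We end with the open questions this leaves.

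\section{Background and preliminaries}
\subsection*{Group theory}
We write $\Fr(X)$ for the free group on $X$, $\Ncl(S)$ for the normal closure
of $S$, and $G'$ for the commutator subgroup of $G$. We let $x^g=g^{-1}xg$ and
$[x,y]=x^{-1}y^{-1}xy$. Products and conjugates of tuples are taken entry by
entry.

For finite $X$, an \emph{$X$-marked group} is a quotient $\Fr(X)/N$, which we
identify with $N$. It has solvable word problem exactly when $N$ is computable.
It is a \emph{marked quotient} of $\la X;R\ra$ when $R\subseteq N$. For finite
$R$ we let
\[
\chi_N(R)=\begin{cases}1&\text{if } R\subseteq N,\\ 0&\text{otherwise.}\end{cases}
\]

\begin{defn}
A \emph{marked invariant} on $X$ is a computable function $\Phi$ from the finite
subsets of $\Fr(X)$ to $\Z$ such that $\Phi(R)$ depends only on $\Ncl(R)$.
\end{defn}

For example, $\chi_N$ is a marked invariant for each computable normal subgroup
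$N$. So is the restriction of any computable invariant to presentations on $X$.

\subsection*{Thompson's group}
The group $F$ consists of the increasing piecewise linear homeomorphisms of
$[0,1]$ with finitely many breakpoints, all dyadic, and with slopes that are
powers of $2$. It acts on the right. A \emph{standard interval} is one of the
form $[i2^{-n},(i+1)2^{-n}]\subseteq[0,1]$. For a standard interval $I$ and
$g\in F$, let $g_I\in F$ be the affine copy of $g$ supported in $I$, and let
$F_I=\{g_I:g\in F\}\cong F$. We use the following well-known facts; see
\cite[Sections~3 and~4]{CFP}.
\begin{enumerate}
\item[(F1)] $F$ has a presentation with two generators and two relators, and
$F/F'\cong\Z^2$.
\item[(F2)] $F'$ is a nonabelian simple group. It consists of the elements that
are the identity near $0$ and $1$.
\item[(F3)] Let $I_1<\dots<I_r$ and $J_1<\dots<J_r$ be two lists, each of
pairwise disjoint standard intervals contained in $(0,1)$. Then some element of
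$F'$ maps each $I_j$ affinely onto $J_j$.
\end{enumerate}
Thompson's groups $T$ and $V$ are f.p., simple, and contain $F$~\cite{CFP}.

\subsection*{Effective inseparability and ceers}
Disjoint sets $A,B\subseteq\omega$ are \emph{effectively inseparable} (e.i.) if
from indices of disjoint c.e.\ sets $W\supseteq A$ and $W'\supseteq B$ one can
compute a number outside $W\cup W'$. No computable set separates such a pair,
and e.i.\ pairs of c.e.\ sets exist~\cite{Soare}.

\begin{rem}\label{rem:ei}
Let $(A,B)$ be e.i., let $C,D$ be disjoint, and let $f$ be a computable function
with $f(A)\subseteq C$ and $f(B)\subseteq D$. Then $(C,D)$ is e.i. Indeed, take
the preimages of $W$ and $W'$, find a number outside both, and apply $f$.
\end{rem}

A ceer $E$ is \emph{uniformly finitely precomplete} (u.f.p.) if there is a
computable function $f(D,e,x)$, where $D$ ranges over finite sets, such that
$f(D,e,x)\mathrel{E}\varphi_e(x)$ whenever $\varphi_e(x)$ converges and is
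$E$-equivalent to a member of $D$. A \emph{diagonal function} for $E$ is a
computable function that maps no number into its own class. We write
$\sim_{PA}$ for provable equivalence of sentences in Peano arithmetic.

\begin{prop}[\cite{Montagna}; see also {\cite[Section~4]{NS}}]\label{prop:Montagna}
A ceer is computably isomorphic to $\sim_{PA}$ if and only if it is u.f.p.\ and
has a diagonal function.
\end{prop}

\section{The computable invariants of marked groups}\label{sec:marked}
By inclusion and exclusion, we turn a marked invariant into a finitely additive
signed measure on the space of normal subgroups of $\Fr(X)$. A binary search
then finds computable points in the support of this measure. The first step is
M\"obius inversion~\cite{Rota}, and the second is modelled on the usual
construction of a decidable completion of a decidable theory. The closest
earlier statement that we know is Kasymov's theorem~\cite{Kasymov} that
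computably separable numbered algebras are approximated by algebras with
co-c.e.\ equality. Here we obtain quotients with decidable equality.

Fix a finite nonempty set $X$, a computable list $v_0,v_1,\dots$ of $\Fr(X)$
without repetitions, and a marked invariant $\Phi$. For disjoint finite sets
$S,T\subseteq\Fr(X)$ let
\[
\Delta(S,T)=\sum_{T'\subseteq T}(-1)^{|T'|}\,\Phi(S\cup T').
\]
For a binary string $\alpha$ let
\[
S_\alpha=\{v_j:\alpha(j)=1\},\qquad T_\alpha=\{v_j:\alpha(j)=0\},\qquad
\mu(\alpha)=\Delta(S_\alpha,T_\alpha).
\]
We identify a subset of $\Fr(X)$ with its characteristic sequence.

\begin{lem}\label{lem:points}
Uniformly in the strings $\alpha$ with $\mu(\alpha)\ne0$, one can compute normal
subgroups $L_\alpha$ of $\Fr(X)$ with the following properties.
\begin{enumerate}
\item $L_\alpha$ extends $\alpha$, and $\mu(\beta)\neq0$ for each initial segment
$\beta$ of $L_\alpha$ with $|\beta|\ge|\alpha|$.
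\item If $R\subseteq\{v_0,\dots,v_{n-1}\}$, then
\begin{equation}\label{eqn:local}
\Phi(R)=\sum_{|\alpha|=n,\ \mu(\alpha)\ne0}\mu(\alpha)\,\chi_{L_\alpha}(R).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
For $v\notin S\cup T$ the definition of $\Delta$ gives
\begin{equation}\label{eqn:split}
\Delta(S,T)=\Delta(S\cup\{v\},T)+\Delta(S,T\cup\{v\}).
\end{equation}
In particular $\mu(\beta)=\mu(\beta0)+\mu(\beta1)$. If some $v\in T$ lies in
$\Ncl(S)$, then the terms of $\Delta(S,T)$ for $T'$ and $T'\cup\{v\}$ cancel, for
each $T'\subseteq T\smallsetminus\{v\}$. Therefore
\begin{equation}\label{eqn:consistent}
\mu(\beta)\ne0\ \Rightarrow\ T_\beta\cap\Ncl(S_\beta)=\emptyset.
\end{equation}

Starting from $\alpha$, repeatedly extend the current string $\beta$ to $\beta0$
if $\mu(\beta0)\neq0$, and to $\beta1$ otherwise. By additivity $\mu$ stays
nonzero. This defines a computable set $L_\alpha$ satisfying~(1). Let
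$v\in\Ncl(L_\alpha)$. For a long enough initial segment $\beta$ of $L_\alpha$ we
have both $v\in\Ncl(S_\beta)$ and $v\in S_\beta\cup T_\beta$. So $v\in S_\beta$ by
\eqref{eqn:consistent}. Hence $L_\alpha$ is a normal subgroup.

For (2), start from $\Phi(R)=\Delta(R,\emptyset)$ and apply \eqref{eqn:split} in
turn to each $v_j\notin R$ with $j<n$. This shows that $\Phi(R)$ is the sum of
the $\mu(\alpha)$ with $|\alpha|=n$ and $R\subseteq S_\alpha$. For these $R$ and
this length, $R\subseteq S_\alpha$ is equivalent to $R\subseteq L_\alpha$
whenever $L_\alpha$ is defined.
\end{proof}

Two uniformly computable sequences $(M_i)$, $(N_i)$ of normal subgroups are
\emph{effectively asymptotic} if from a word $v$ one can compute $i_0$ such that
$v\in M_i\Leftrightarrow v\in N_i$ for all $i\ge i_0$.

\begin{thm}\label{thm:marked}
The marked invariants on $X$ are exactly the functions
\begin{equation}\label{eqn:series}
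\Phi=c+\sum_{i\in\omega}c_i\,(\chi_{M_i}-\chi_{N_i}),
\end{equation}
where $c\in\Z$, $(c_i)$ is a computable sequence of integers, and $(M_i)$,
$(N_i)$ are effectively asymptotic sequences of normal subgroups of $\Fr(X)$.
\end{thm}

\begin{proof}
Given $R$, we can compute an index beyond which all terms of \eqref{eqn:series}
vanish at $R$. Each term depends only on $\Ncl(R)$. So \eqref{eqn:series}
defines a marked invariant.

Conversely, let $\Phi$ be a marked invariant. After subtracting a constant we
may assume that $\Phi(\emptyset)=0$. Let $\Phi_n$ be the function on the right
side of \eqref{eqn:local}. Then $\Phi_0=0$, and for each $R$ we have
$\Phi_n(R)=\Phi(R)$ for all large $n$. Call $\alpha$ \emph{branching} if both
$\mu(\alpha0)$ and $\mu(\alpha1)$ are nonzero. We claim that
\[
\Phi_{n+1}-\Phi_n=\sum_{|\alpha|=n,\ \alpha\text{ branching}}
\mu(\alpha1)\,(\chi_{L_{\alpha1}}-\chi_{L_{\alpha0}}).
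\]
If $\alpha$ is not branching, then either $\mu$ vanishes on
$\alpha,\alpha0,\alpha1$, or exactly one of $\alpha0,\alpha1$ has the same
measure and the same subgroup as $\alpha$ while the other has measure zero. In
both cases $\alpha$ contributes nothing to the difference. If $\alpha$ is
branching, then either $\mu(\alpha)=0$ or $L_\alpha=L_{\alpha0}$. In both cases
additivity shows that $\alpha$ contributes the displayed term.

The subgroups $L_{\alpha0}$ and $L_{\alpha1}$ agree on $v_j$ for $j<|\alpha|$.
List all strings in order of length, and give each nonbranching string the
coefficient $0$ and the pair $(\Fr(X),\Fr(X))$. This yields \eqref{eqn:series}.
\end{proof}

\begin{cor}\label{cor:marked}
Two f.p.\ $X$-marked groups agree on all marked invariants if and only if they
have the same marked quotients with solvable word problem.
\end{cor}

\begin{proof}
If the quotients are the same, apply \eqref{eqn:series}. If they are not, some
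$\chi_N$ with $N$ computable distinguishes the two groups.
\end{proof}

So far we have used only that $\Ncl$ is a closure operator of finite character.
The same results therefore hold for finite presentations of semigroups or rings.
The next result is specific to groups. Its two hypotheses are clearly necessary.

\begin{cor}\label{cor:recognition}
Let $|X|\ge2$, and let $R\subseteq\Fr(X)$ be finite with $\Ncl(R)\neq1$. There is
a finite set $R'$ with $\Ncl(R')\subsetneq\Ncl(R)$ such that $\Phi(R')=\Phi(R)$
for every marked invariant $\Phi$. In particular, it is undecidable whether a
finite set has the same normal closure as $R$.
\end{cor}

\begin{proof}
By Miller~\cite{Miller81} there is a nontrivial f.p.\ group $D$ all of whose
nontrivial quotients have unsolvable word problem. By Schupp~\cite{Schupp}, $D$
embeds in a two-generator simple group $S$.

The group $N=\Ncl(R)$ is the fundamental group of the Cayley graph of
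$\la X;R\ra$. It is free of rank at least $2$, with a basis indexed by the edges
outside a spanning tree. Define an epimorphism $\psi\colon N\to S$ by sending two
basis elements to generators of $S$ and the others to $1$. Let $(g_i)$ be coset
representatives of $N$ in $\Fr(X)$, and let
$\Psi(r)=(\psi(g_irg_i^{-1}))_i$ for $r\in N$. Only finitely many translates of a
loop pass through the two chosen edges, so $\Psi(r)$ has finite support. The
kernel $M$ of $\Psi$ is the intersection of the conjugates of $\ker\psi$. Hence
$M$ is normal in $\Fr(X)$, and $M\ne N$.

Let $H=\Psi(N)$ and let $J$ be a finite set of indices. The projection of $H$ to
$S^J$ is a subdirect product of finitely many copies of the nonabelian simple
group $S$. So it is isomorphic to a direct power of $S$, and so are its normal
subgroups. The elements of $H$ supported in $J$ form a subgroup that projects
isomorphically onto such a normal subgroup. Consequently $N/M\cong H$ is
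generated by copies of $S$, and hence by copies of $D$.

It follows that there are finitely many tuples from $N$ and a finite set
$R'\subseteq M$ such that, modulo $R'$, each tuple satisfies the relators of $D$
and each $r\in R$ lies in the subgroup generated by the tuples. In a marked
quotient of $\la X;R'\ra$ with solvable word problem, each tuple generates a
quotient of $D$ with solvable word problem. So the tuples are trivial there, and
the relators $R$ hold. Since also $R'\subseteq\Ncl(R)$,
Corollary~\ref{cor:marked} applies.
\end{proof}

\section{Equations over $F$ that force their own solution}\label{sec:F}
The test $\chi_N$ depends on the marking. To see that some quotients with
solvable word problem are invisible to abstract invariants, we add generators
and relations to $F$ so that a computation is carried out and yet, if it halts,
the group does not change.

Computations were encoded by means of Thompson's groups in~\cite{MT}, and
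solvability of equations over $F$ is known to be undecidable~\cite{EL}. We need
more than the existence of a solution: its value has to be a formal
\emph{consequence} of the equations. We first simulate one step of a machine by
a word map, using commutators as logical gates in the manner of~\cite{MR}. A
wreath recursion, a device used for related purposes in~\cite{BM}, then places
the successive configurations on disjoint intervals. Such a recursion alone does
not determine its solution. To cut it off, we let the machine carry a conjugate
of one of the unknowns, and compare that conjugate with the running time.

A \emph{system over $F$} is a finite set $\Sigma$ of equations in a finite set
$Z$ of unknowns, with constants from $F$. We write
$F_\Sigma=(F*\Fr(Z))/\Ncl(\Sigma)$.

A \emph{counter machine} has finitely many states, among them an initial state
and some halting states. It has integer counters $m_1,\dots,m_d$, which are
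initially $0$. Each nonhalting state $q$ has an instruction
$(i(q),q^0,q^1,\delta(q))$ with $\delta(q)\in\{-1,0,1\}^d$. The machine moves to
$q^0$ if $m_{i(q)}=0$ and to $q^1$ otherwise, and then adds $\delta(q)$ to the
counters. An algorithm with no input and a given finite set of possible outputs
can be effectively converted into a counter machine with one halting state for
each output~\cite{Minsky}.

\begin{thm}\label{thm:machine}
From a counter machine one can compute a system $\Sigma$ over $F$, with a
distinguished unknown $y_q$ for each halting state $q$, such that the following
hold.
\begin{enumerate}
\item If the machine halts in state $q$, then the natural map $F\to F_\Sigma$ is
an isomorphism. Under this isomorphism $y_q\in F'\smallsetminus\{1\}$, and
$y_{q'}=1$ for the other halting states $q'$.
\item Whether or not the machine halts, all unknowns lie in the normal closure
of the image of $F'$ in $F_\Sigma$.
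\end{enumerate}
\end{thm}

We begin by choosing the constants, which do not depend on the machine.

\begin{lem}\label{lem:constants}
There are standard intervals $L\subseteq I\subseteq J\subseteq(0,1)$, elements
$s,h\in F'$, and elements $a,b,k$ of $K=F_I$, such that with $t=s^h$:
\begin{enumerate}
\item $s$ is supported in $J$, and the intervals $Is^j$, $j\in\Z$, are pairwise
disjoint;
\item $Jh=L$ lies in the interior of $I$, so that $t\in K$ and $K^h\le K'$;
\item $Lk\cap L=\emptyset$;
\item $(t^m)^a\,((t^m)^b)^{-1}=(t^m)^h$ for all $m\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J=[1/4,1/2]$, and let $A<B$ be disjoint standard intervals in $J$. Take
$\tau\in F$ with no fixed point in $(0,1)$, and put $s=\tau_A\tau_B^{-1}$. Choose a
standard interval $I$ in the interior of $A$ with $I\cap Is=\emptyset$. Since $s$
is increasing, (1) follows. Choose disjoint standard intervals $L<L'$ in the
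interior of $I$. By (F3) some $h\in F'$ maps $J$ affinely onto $L$. This
gives~(2), by (F2) applied to $K$.

The standard intervals $Ah<Bh$ and $Ah^2<Bh^2$ all lie in $L$. By (F3) applied to
$K$, there are $k,a,b\in K$ that act affinely as follows:
\[
k\colon L\mapsto L',\qquad a\colon(Ah,Bh)\mapsto(Ah^2,L'),\qquad
b\colon(Ah,Bh)\mapsto(Bh^2,L').
\]
Then (3) holds. Since $t^m=\tau^m_{Ah}\tau^{-m}_{Bh}$, we obtain
\[
(t^m)^a((t^m)^b)^{-1}
=\tau^m_{Ah^2}\tau^{-m}_{L'}\,\tau^{m}_{L'}\tau^{-m}_{Bh^2}=(t^m)^h.\qedhere
\]
\end{proof}

Let $c_1,c_2$ be generators of $K\cong F$. Note that $K\le F'$.

Now fix a machine. Add to it a counter $m_0$, the \emph{clock}, which starts at
$1$ and increases by $1$ at every step; thus $\delta_0(q)=1$. Let $Y$ be the tuple
consisting of the variables
\[
C_{q,1},\,C_{q,2}\ \ (q\text{ a state}),\qquad U_0,\dots,U_d,\qquad P.
\]
Let $\Gamma$ be a group with a homomorphism $F\to\Gamma$, which we suppress in
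the notation. For a configuration $(q,\bar m)$ and $p\in\Gamma$, let
$x(q,\bar m,p)$ be the tuple in $\Gamma$, indexed by $Y$, that is given by
\[
C_{q,\nu}=c_\nu,\qquad C_{q',\nu}=1\ \ (q'\ne q),\qquad U_i=t^{m_i},\qquad P=p.
\]
A tuple $w$ of words in $\Fr(Y)$, itself indexed by $Y$, maps such tuples to such
tuples by substitution. This map commutes with simultaneous conjugation. We
write $\mathbf 1$ for the tuple of identity elements.

\begin{lem}\label{lem:step}
From the machine one can compute a tuple $w$ of words in $\Fr(Y)'$, indexed by
$Y$, and a word $u\in\Fr(Y)$, with the following property. Let $\Gamma$ be as
above, let $p\in\Gamma$ satisfy $p^a(p^b)^{-1}=p^h$, and let $x=x(q,\bar m,p)$.
\begin{enumerate}
\item If $q$ is nonhalting and the next configuration is $(q',\bar m')$, then
$w(x)=x(q',\bar m',p)^h$ and $u(x)=1$.
\item If $q$ is halting, then $w(x)=\mathbf 1$ and $u(x)=(pt^{-m_0})^h$.
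\end{enumerate}
\end{lem}

\begin{proof}
For each $g\in K$ that occurs below, fix a word in $c_1,c_2$ representing it. Let
$g[r]$ be that word in the variables $C_{r,1},C_{r,2}$, where $r$ is a state. On
$x$ it takes the value $g$ if $r=q$, and $1$ otherwise. If $g\in K'$, then
$g[r]\in\Fr(Y)'$, because $K/K'$ is free abelian on $c_1,c_2$.

For $v\in\Fr(Y)$ put
\[
E_r(v)=v^{a[r]}\,(v^{b[r]})^{-1}\in\Fr(Y)'.
\]
If $r\ne q$, its value on $x$ is $1$. If $r=q$ and $v(x)$ is $p$ or a power of
$t$, its value is $v(x)^h$, by the hypothesis on $p$ and
Lemma~\ref{lem:constants}(4).

Next we test for zero. Let $f=[c_1,c_2]^h\in K'\smallsetminus\{1\}$. For
nonhalting $r$ put
\[
Z_r=\bigl[\,(c_1^h)[r]^{\,U_{i(r)}},\ (c_2^h)[r]\,\bigr].
\]
We have $[(c_1^h)^{t^m},c_2^h]=[c_1^{s^m},c_2]^h$, which is trivial for $m\ne0$ by
Lemma~\ref{lem:constants}(1). So the value of $Z_r$ on $x$ is $f$ if $r=q$ and
$m_{i(q)}=0$, and it is $1$ otherwise. Since $K'$ is simple and contains
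$c_\nu^h$, we can write $c_\nu^h=\prod_l(f^{\varepsilon_l})^{g_l}$ with $g_l\in K$
and $\varepsilon_l=\pm1$. Put
\[
Z^0_{r,\nu}=\prod_l(Z_r^{\varepsilon_l})^{g_l[r]},\qquad
Z^1_{r,\nu}=(c_\nu^h)[r]\cdot(Z^0_{r,\nu})^{-1}.
\]
Both words lie in $\Fr(Y)'$. On $x$, the word $Z^0_{r,\nu}$ has value $c_\nu^h$ if
$r=q$ and $m_{i(q)}=0$. The word $Z^1_{r,\nu}$ has value $c_\nu^h$ if $r=q$ and
$m_{i(q)}\ne0$. In all other cases their values are $1$.

With $r$ ranging over the nonhalting states in a fixed order, let $w$ be given by
\[
C_{r',\nu}\mapsto\prod_{r^0=r'}Z^0_{r,\nu}\prod_{r^1=r'}Z^1_{r,\nu},\qquad
U_i\mapsto\prod_rE_r\bigl(U_i\cdot t[r]^{\delta_i(r)}\bigr),\qquad
P\mapsto\prod_rE_r(P).
\]
Finally let $u=\prod_rE_r(P)E_r(U_0)^{-1}$, where $r$ now ranges over the halting
states. On $x$ only the factors with $r=q$ can be nontrivial, and (1) and (2)
follow from the values computed above.
\end{proof}

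\begin{proof}[Proof of Theorem~\ref{thm:machine}]
The unknowns are the entries of $Y$ and one further letter $z$. Let
$y_q=C_{q,1}$. Let $x_0=x(q_0,\bar m,z^h)$, where $(q_0,\bar m)$ is the initial
configuration. The system $\Sigma$ states the following.
\begin{enumerate}
\item[(E1)] $(z^h)^a((z^h)^b)^{-1}=(z^h)^h$.
\item[(E2)] $Y=x_0\cdot w(Y)^s$.
\item[(E3)] Each entry of $x_0$ commutes with each entry of $Y^s$.
\item[(E4)] $u(Y)=1$.
\item[(E5)] Each entry of $Y^h$ commutes with $s^{hk}$ and with $z^{hk}$.
\item[(E6)] Each entry of $Y$ commutes with each entry of $Y^z$.
\end{enumerate}

All constants lie in $F'$. If they are made trivial, then (E1) gives $z=1$, so
$x_0=\mathbf1$. By (E6) the entries of $Y$ then commute, so $w(Y)=\mathbf1$. Hence
$Y=\mathbf1$ by (E2). This proves (2).

For (1), suppose that the machine halts after $N$ steps. Then $n=N+1$ is the
final value of the clock. Let $(q_j,\bar m_j)$ be the configuration after $j$
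steps, and put $x_j=w^j(x_0)$, where $w^j$ is the $j$-th iterate of $w$. In any
group in which (E1) holds, Lemma~\ref{lem:step} with $p=z^h$ gives
\begin{equation}\label{eqn:run}
\begin{gathered}
x_j=x(q_j,\bar m_j,z^h)^{h^j}\quad(j\le N),\qquad x_j=\mathbf1\quad(j\ge n),\\
u(x_j)=1\quad(j<N),\qquad u(x_N)=(zs^{-n})^{h^{n+1}}.
\end{gathered}
\end{equation}

\smallskip
\emph{The system has a solution in $F$.} Put $z=s^n$. Then $z^h=t^n$, so (E1)
holds by Lemma~\ref{lem:constants}(4). By \eqref{eqn:run} all entries of the
$x_j$ lie in $K$, and $u(x_j)=1$ for all $j\le N$. Put
\begin{equation}\label{eqn:solution}
Y=x_0\,x_1^{s}\,x_2^{s^2}\cdots x_N^{s^N}.
\end{equation}
The factors are supported in the pairwise disjoint intervals $I,Is,\dots,Is^N$.
Hence $v(Y)=\prod_{j\le N}v(x_j)^{s^j}$ for every word $v$. Since
$x_n=\mathbf1$, this gives (E2), and it also gives (E4). The remaining equations
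hold because of disjoint supports. The entries of $Y^s$ are supported in
$Is\cup\dots\cup Is^n$, which gives (E3). Those of $Y^z$ are supported in
$Is^n\cup\dots\cup Is^{n+N}$, which gives (E6). Those of $Y^h$ are supported in
$L$, while $s^{hk}$ and $z^{hk}$ are supported in $Lk$, which gives (E5).

This solution defines a retraction $F_\Sigma\to F$, so $F\to F_\Sigma$ is
injective. In the solution, $y_{q_N}=c_1^{h^Ns^N}\in F'\smallsetminus\{1\}$, and
$y_{q'}=1$ for every other halting state $q'$. It remains to show that
$F\to F_\Sigma$ is onto.

\smallskip
\emph{The equations force this solution.} We now compute in $F_\Sigma$. Let $H$ be
the subgroup generated by the entries of $Y$. Let $Y_j=w^j(Y)$, a tuple of
elements of $H$. By (E2) we have $Y_0=x_0Y_1^s$, and by (E3) the entries of $x_0$
commute with $H^s$. Hence $v(Y_0)=v(x_0)v(Y_1)^s$ for every word $v$. Replacing
$v$ by $v\circ w^j$, we obtain
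\begin{equation}\label{eqn:tail}
v(Y_j)=v(x_j)\,v(Y_{j+1})^s\qquad\text{for all }j\ge0\text{ and }v\in\Fr(Y).
\end{equation}
Put $g=zs^{-n}$. By (E4), \eqref{eqn:run} and \eqref{eqn:tail}, induction on $j$
shows that $u(Y_j)=1$ for $j\le N$. The case $j=N$ of \eqref{eqn:tail} now reads
\begin{equation}\label{eqn:test}
g^{h^{n+1}}\cdot u(Y_n)^s=1.
\end{equation}

First we show that $g$ centralizes $H$. By \eqref{eqn:test}, $g^{h^{n+1}}$ lies in
$H^s$. As $c_1,c_2$ are entries of $x_0$, (E3) implies that it commutes with $K$.
In particular it commutes with $k^{h^n}\in K$. So $g^h$ commutes with $k$, that
is,
\[
g^h=g^{hk}=z^{hk}(s^{hk})^{-n}.
\]
By (E5) the right side centralizes $H^h$. Hence $g$ centralizes $H$.

Since $z=gs^n$, it follows that $H^z=H^{s^n}$. So $H$ commutes with $H^{s^n}$, by
(E6). For $j\ge n$ we have $x_j=\mathbf1$, and therefore $Y_j=Y_{j+1}^s$ by
\eqref{eqn:tail}. Thus $Y_n=Y_{2n}^{s^n}$. The entries of $Y_n$ therefore lie in
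the abelian group $H\cap H^{s^n}$. The words of $w$ lie in $\Fr(Y)'$, so
$Y_{n+1}=w(Y_n)=\mathbf1$. Hence
\[
Y_n=Y_{n+1}^s=\mathbf 1.
\]
Now \eqref{eqn:test} gives $g=1$, that is, $z=s^n$. So all the $x_j$ have entries
in $F$. Finally, \eqref{eqn:tail} and $Y_n=\mathbf1$ give \eqref{eqn:solution}.
Every unknown thus lies in the image of $F$, as required.
\end{proof}

\begin{rem}\label{rem:pushout}
Let $G$ be f.p.\ and let $\theta\colon F\to G$ be a homomorphism. To \emph{attach
$\Sigma$ along $\theta$} means to add the unknowns to $G$ as generators, and the
equations as relations, with each constant replaced by its image under $\theta$.
The result is the pushout of $G\leftarrow F\to F_\Sigma$. If the machine halts in
state $q$, it is therefore $G$ again. In that case a further relation $y_{q'}=1$
has no effect for $q'\ne q$. For $q'=q$ it factors out exactly
$\Ncl(\theta(F'))$, because $F'$ is simple.
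\end{rem}

\section{The computable invariants of abstract groups}
We first read off a family of inseparable pairs from
Theorem~\ref{thm:machine}. These pairs then restrict the subgroups $L_\alpha$ of
Section~\ref{sec:marked}.

\begin{thm}\label{thm:ei}
Let $G$ be a f.p.\ group, let $\theta\colon F\to G$ be a homomorphism, and let
$\overline G=G/\Ncl(\theta(F'))$. Then either $G\cong\overline G$, or the sets of
finite presentations of $G$ and of $\overline G$ are effectively inseparable. In
both cases $\Phi(G)=\Phi(\overline G)$ for every computable invariant $\Phi$.
\end{thm}

\begin{proof}
The group $\overline G$ is f.p., since $F'$ is the normal closure of one element.
Let $(A,B)$ be an e.i.\ pair of c.e.\ sets. Given $e$, take a counter machine that
halts in a state $q$ if $e\in A$, and in a different state $q'$ if $e\in B$.
Attach its system to $G$ along $\theta$, and add the relation $y_{q'}=1$. This
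gives a finite presentation $\pi_e$, computable from $e$. By
Remark~\ref{rem:pushout}, $\pi_e$ presents $G$ if $e\in A$, and $\overline G$ if
$e\in B$. Now apply Remark~\ref{rem:ei}.
\end{proof}

Recall that $\CC$ is the class of finitely generated groups with solvable word
problem and no subgroup isomorphic to $F$. Let $\kappa(G)$ be the intersection of
the normal subgroups $N$ of $G$ with $G/N\in\CC$, so that $G_\CC=G/\kappa(G)$.

\begin{thm}\label{thm:main}
Let $\Phi$ be a computable invariant. If $G$ and $H$ are f.p.\ groups with
$G_\CC\cong H_\CC$, then $\Phi(G)=\Phi(H)$.
\end{thm}

\begin{proof}
Let $G=\la X;R\ra$ with $X\neq\emptyset$. Apply Lemma~\ref{lem:points} to the
restriction of $\Phi$ to presentations on $X$. We claim that every group
$\Fr(X)/L_\alpha$ belongs to $\CC$.

Its word problem is solvable. Suppose that it contains $F$. Then there are words
$f_1,f_2$ such that the two defining relators of $F$, evaluated at $f_1,f_2$, lie
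in $L_\alpha$, while $f=[f_1,f_2]$ does not. Take an initial segment $\beta$ of
$L_\alpha$, with $|\beta|\ge|\alpha|$, so long that these two relators are in
$S_\beta$ and $f\in T_\beta$. For each $T'\subseteq T_\beta\smallsetminus\{f\}$, the
words $f_1,f_2$ define a homomorphism $\theta\colon F\to\la X;S_\beta\cup T'\ra$
with $\Ncl(\theta(F'))=\Ncl(f)$. By Theorem~\ref{thm:ei},
\[
\Phi(S_\beta\cup T')=\Phi(S_\beta\cup T'\cup\{f\}).
\]
So the terms of $\mu(\beta)$ cancel in pairs, contrary to
Lemma~\ref{lem:points}(1). This proves the claim.

Let $R'$ be a finite set of words that represent elements of $\kappa(G)$. By the
claim, $\chi_{L_\alpha}(R\cup R')=\chi_{L_\alpha}(R)$ for all $\alpha$. Hence
\eqref{eqn:local} yields
\begin{equation}\label{eqn:kappa}
\Phi(\la X;R\cup R'\ra)=\Phi(G).
\end{equation}

Now let $H=\la Y;S\ra$ with $Y$ nonempty and disjoint from $X$. Identify $G_\CC$
and $H_\CC$ with one group $Q$, which is then generated by $X$ and also by $Y$.
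Choose words $u_x\in\Fr(Y)$ and $v_y\in\Fr(X)$ such that $x=u_x$ and $y=v_y$ in
$Q$. Let
\[
D=\la X\cup Y;\ R,\ S,\ x=u_x\ (x\in X),\ y=v_y\ (y\in Y)\ra.
\]
All these relations hold in $Q$. Eliminating the generators $Y$, we obtain a
presentation $\la X;R\cup R'\ra$ of $D$ in which $R'$ is finite and represents
elements of $\kappa(G)$. So $\Phi(D)=\Phi(G)$ by \eqref{eqn:kappa}. By symmetry
$\Phi(D)=\Phi(H)$.
\end{proof}

\begin{cor}\label{cor:examples}\mbox{}
\begin{enumerate}
\item If a decidable property distinguishes a f.p.\ group $G$ from the trivial
group, then $G$ has a nontrivial quotient with solvable word problem and no
subgroup isomorphic to $F$.
\item The isomorphism classes of $F$ and $\Z^2$ are effectively inseparable.
\item The isomorphism class of a f.p.\ simple group containing $F$, such as $T$
or $V$, is effectively inseparable from that of the trivial group.
\end{enumerate}
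\end{cor}

\begin{proof}
The first item is Theorem~\ref{thm:main} with $H=1$. The other two are instances
of Theorem~\ref{thm:ei}.
\end{proof}

The group $V$ has solvable word problem. So by (3), the criterion of
Corollary~\ref{cor:marked} does not carry over to abstract groups.

\section{A class on which isomorphism is provable equivalence}
Let $\TT$ be the class of f.p.\ groups that are generated by their subgroups
isomorphic to $F'$. It contains the trivial group and every f.p.\ simple group
containing $F$, and it is closed under free products.

The group $F'$ is simple and contains a copy of $F$. So a f.p.\ group $G$ is in
$\TT$ if and only if there are finitely many homomorphisms
$\theta_r\colon F\to G$ such that the subgroups $\theta_r(F')$ normally generate
$G$. By (F1) this is a $\Sigma^0_1$ condition on a presentation, and witnesses can
be found by search. Fix a computable list $\pi_0,\pi_1,\dots$, without
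repetitions, of all finite presentations of groups in $\TT$. Let $\cong_\TT$ be
the ceer that holds of $i,j$ when $\pi_i$ and $\pi_j$ present isomorphic groups.

\begin{thm}\label{thm:PA}
The ceer $\cong_\TT$ is computably isomorphic to $\sim_{PA}$.
\end{thm}

\begin{proof}
We use Proposition~\ref{prop:Montagna}. The index of a presentation of a group in
$\TT$ can be found by search, so it is enough to describe presentations. The map
$G\mapsto G*V$ is a diagonal function, because it increases the rank by Grushko's
theorem~\cite{LS}.

To show that $\cong_\TT$ is u.f.p., let $D,e,x$ be given. We may assume that $D$
is nonempty. Let $G_1,\dots,G_m$ be the groups presented by the $\pi_i$ with
$i\in D$. For each $l$ find finitely many homomorphisms
$\theta_{l,r}\colon F\to G_l$ that witness $G_l\in\TT$. Take a counter machine with
halting states $q_1,\dots,q_m$ that behaves as follows. It waits for
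$\varphi_e(x)$ to converge, and then searches for an isomorphism between the
group presented by $\pi_{\varphi_e(x)}$ and some $G_l$. When it finds one, it
halts in $q_l$. Let $\Sigma$ be its system.

Start from $G_1*\dots*G_m$. Along each $\theta_{l,r}$ attach a separate copy of
$\Sigma$, and impose on this copy the relations $y_{q_{l'}}=1$ for all $l'\ne l$.
Call the resulting group $\Gamma$. By Theorem~\ref{thm:machine}(2), the images of
the $\theta_{l,r}(F')$ normally generate $\Gamma$. So $\Gamma\in\TT$, whether or
not the machine halts. Let $f(D,e,x)$ be the index of this presentation.

Suppose that $\varphi_e(x)$ converges and is equivalent to a member of $D$. Then
the machine halts in some $q_l$, and $\pi_{\varphi_e(x)}$ presents $G_l$. By
Remark~\ref{rem:pushout}, the copies of $\Sigma$ do not change the free product.
The extra relations have no effect for the copies attached to $G_l$. For
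$l'\ne l$ they factor out all the $\theta_{l',r}(F')$, and hence $G_{l'}$. Thus
$\Gamma\cong G_l$, and $f(D,e,x)\cong_\TT\varphi_e(x)$.
\end{proof}

We close with the problem of an exact criterion for abstract groups. If a group
$H$ has decidable existential theory, then the existence of a nontrivial
homomorphism to $H$ is a decidable property. So for a f.p.\ group $G$, each of
the following conditions implies the next:
\begin{enumerate}
\item[(a)] $G$ has a nontrivial homomorphism to a group with decidable
existential theory;
\item[(b)] some decidable property distinguishes $G$ from the trivial group;
\item[(c)] $G$ has a nontrivial quotient in $\CC$.
\end{enumerate}
We do not know whether either implication can be reversed. The f.p.\ simple
groups that do not contain $F$ are a natural test case. They all satisfy (c). Do
any of the infinite ones satisfy (b)?

\end{document}
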